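\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\H{\mathbf{H}}
\def\n{\mathfrak{n}}
\def\e{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Rank one lattices with exotic actions on the sphere at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $C^{1+\alpha}$ actions of cocompact lattices in $\mathrm{SU}(n,1)$ for $n \geq 3$, in $\mathrm{Sp}(n,1)$ for $n \geq 2$, and in $F_4^{-20}$ which are topologically conjugate, but not bi-Lipschitz conjugate, to the standard action on the sphere at infinity. These actions have nontrivial deformations, even when the lattice has property (T). In the class $C^{1+\alpha}$ this gives a negative answer to a question of Gorodnik and Spatzier. The actions come from smooth Anosov flows which are orbit equivalent to the geodesic flow and whose unstable expansion rates have ratio strictly less than $2$.
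\end{abstract}

\maketitle

\section{Introduction}

A lattice in a semisimple Lie group $G$ acts on the flag manifolds of $G$, and in higher rank the topology of this action goes a long way towards determining its differentiable structure. Kanai \cite{Kanai} and Katok and Spatzier \cite{KS} proved local rigidity theorems for cocompact lattices. Gorodnik and Spatzier \cite{GS} proved a global theorem: a smooth action of an irreducible higher rank lattice which is topologically conjugate to a standard one, and which has a differentiable sink, is smoothly conjugate to it. Rigidity of this kind needs very little regularity. By work of Brown, Rodriguez Hertz, and Wang \cite{BRW}, every $C^{1+\alpha}$ action with infinite image of a lattice in $\mathrm{SL}(n,\R)$, $n \geq 3$, on a closed connected $(n-1)$-manifold is differentiably conjugate to a projective action.

For surface groups such statements fail because of Teichm\"{u}ller space. Gorodnik and Spatzier point this out and ask whether lattices in the other rank one groups are more rigid. For real hyperbolic lattices it is easy to change the $C^{1+\alpha}$ structure at infinity. One perturbs the metric, and the horospherical foliations remain differentiable by the argument of Hirsch and Pugh \cite{HP}. That argument requires the fastest unstable rate of the geodesic flow to be less than twice the slowest one.

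In the remaining rank one geometries the two rates are exactly $1$ and $2$, and the known results all point towards rigidity. By theorems of Hern\'{a}ndez \cite{Her}, Yau and Zheng \cite{YZ}, and Mok, Siu, and Yeung \cite{MSY}, the closed manifolds in question carry no strictly $1/4$-pinched metric. So no change of metric brings one within reach of the curvature hypothesis of \cite{HP}. In the quaternionic and Cayley cases the lattices have property (T), and Pansu \cite{Pansu} showed that every quasiconformal homeomorphism of the sphere at infinity is induced by an isometry. Local rigidity of the boundary action has been studied by Sullivan \cite{Sul}, Yue \cite{Yue}, and Connell, Nguyen, and Spatzier \cite{CNS}, and Butler \cite{But} has characterized the symmetric metrics, among nearby ones, by their Lyapunov exponents.

Our main result is that these boundary actions are nevertheless flexible. Throughout the paper $\H = \F\H^n$ is one of
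\[
\mathbb{C}\H^n \ (n \geq 3), \qquad \mathbb{H}\H^n \ (n \geq 2), \qquad \mathbb{O}\H^2,
\]
with sectional curvatures in $[-4,-1]$. We let $G$ be the identity component of its isometry group and put $k = \dim_\R \F - 1 \in \{1,3,7\}$.

\begin{theorem}\label{thm:main}
Let $0 < \alpha < 1/(4k+3)$. Every cocompact lattice in $G$ has a torsion-free subgroup $\Gamma$ of finite index with a one-parameter family of $C^{1+\alpha}$ actions $\rho_\sigma$ on the standard sphere of dimension $\dim \H - 1$, continuous in the $C^1$ topology, such that
\begin{enumerate}
\item each $\rho_\sigma$ is topologically conjugate to the standard action on $\partial \H$.
\item for every $\gamma \neq 1$, the smallest and largest moduli $\mu_-$ and $\mu_+$ of the eigenvalues of $D\rho_\sigma(\gamma)$ at the repelling fixed point satisfy $\mu_- > 1$ and $\mu_+^{1+\alpha} < \mu_-^2$.
\item no $\rho_\sigma$ is bi-Lipschitz conjugate to the standard action, or to $\rho_{\sigma'}$ for $\sigma' \neq \sigma$.
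\end{enumerate}
\end{theorem}

For the standard action one has $\mu_+ = \mu_-^2$. Theorem \ref{thm:main} is deduced from the following result about flows. A metric with curvatures in $[-b^2,-1]$ has a geodesic flow whose unstable rates lie in $[1,b]$, and so the result shows that the bound $b \geq 2$ of \cite{Her}, \cite{YZ}, and \cite{MSY} does not extend from metrics to Anosov flows.

\begin{theorem}\label{thm:flow}
Let $\kappa = 2 - 1/(2k+2)$ and $0<\e<1$. There is a constant $L$ with the following property. If the closed manifold $M = \Gamma \backslash \H$, $\Gamma < G$, has no closed geodesic of length at most $L$, then its geodesic flow is joined by a path of $C^\infty$ Anosov flows to a flow $f_t$ such that, for some $C$ and all $t \geq 0$,
\begin{align*}
C^{-1}e^{(1-\e)t}|\xi| \leq |Df_t \xi| &\leq Ce^{(\kappa+\e)t}|\xi| && \text{for all unstable vectors } \xi, \\
|Df_t \xi| &\leq Ce^{-(1-\e)t}|\xi| && \text{for all stable vectors } \xi.
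\end{align*}
\end{theorem}

Let us be clear about the scope of these Theorems. The actions in \cite{GS} are of class $C^\infty$, and we do not decide the question in that class. We also say nothing about $\mathbb{C}\H^2$, because Lemma \ref{lem:twist} needs four horizontal directions. The passage to a subgroup of finite index serves only to remove short closed geodesics.

\subsection*{Outline of the construction of the flow $f_t$}
An unstable leaf of the geodesic flow is a copy of a two-step nilpotent group $N$. The flow expands the horizontal directions of $N$ at rate $1$ and the central directions at rate $2$. In Section \ref{sec:twist} we construct, for each of $k$ central directions, a periodic diffeomorphism of $N$ whose derivative makes that direction horizontal at every point. Apply these $k$ diffeomorphisms in turn, flowing for a long time $T$ before and after each one. Then no vector can be central during all $k+1$ waiting periods, and the largest expansion drops by a factor of $e^T$. The cost is a constant which does not depend on $T$.

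The geodesic flow has no global cross-section on which to insert these maps. In Section \ref{sec:flow} we instead find disjoint long flow boxes in which every orbit spends a definite proportion of its time. We insert the diffeomorphisms there at a very small scale, so that the cutoff functions vary slowly in comparison. In Section \ref{sec:action} we show that the weak stable foliation of the new flow is $C^{1+\alpha}$, and we let $\Gamma$ act on its space of leaves.

Several of the ingredients have a history. The spirals in Section \ref{sec:twist} are those of Nash \cite{Nash} and of Gromov's convex integration \cite{Gro}. Alternating a horizontal approximation with a large dilation is also how Wenger and Young \cite{WY} build H\"{o}lder maps to the Heisenberg group. Lowering a Lyapunov exponent by mixing two invariant directions is done, on average, by Shub and Wilkinson \cite{SW} and by Baraviera and Bonatti \cite{BB}; here the exponent has to drop along every orbit. Lemma \ref{lem:boxes} adapts the general position argument behind the topological towers of Bonatti and Crovisier \cite{BC}, and is related to the covers in \cite{KR} and \cite{HW}. The passage between Anosov flows and boundary actions follows Ghys \cite{Ghys}.

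\section{Diffeomorphisms that make a central direction horizontal}\label{sec:twist}

In this Section we recall the structure of the group $N$ and then prove the key Lemma of the paper (Lemma \ref{lem:twist}).

\subsection{The group $N$ and its nilmanifold}
The nilpotent Iwasawa subgroup $N$ of $G$ is of Heisenberg type (see \cite{CDKR}). Its Lie algebra is the orthogonal sum $\n = \n_1 \oplus \n_2$ of the horizontal space $\n_1 = \F^{n-1}$ and the center $\n_2 = \operatorname{Im} \F$. The bracket is given by $\langle [v,w], Z \rangle = \langle J_Z v, w \rangle$, where $J_Z$ is multiplication by $Z$. Each $J_Z$ is skew-symmetric, and
\begin{equation}\label{eqn:H type}
\langle J_Z v, J_{Z'} v \rangle = |v|^2 \langle Z, Z' \rangle, \qquad [v, J_Z v] = |v|^2 Z.
\end{equation}
Note that $p = \dim \n_1 \geq 4$. Let $Z_1, \dots, Z_k$ be the standard orthonormal basis of $\n_2$. Each $J_{Z_j}$ permutes the standard basis of $\n_1$ up to sign. The dilation $\delta_r$ is the automorphism of $N$, and of $\n$, which multiplies $\n_1$ by $r$ and $\n_2$ by $r^2$.

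In exponential coordinates the product is $(x,z)(x',z') = (x+x', z+z'+\frac12[x,x'])$. The points with $x \in 2\Z^p$ and $z \in \Z^k$ form a cocompact lattice $\Lambda$, and we put $Q = \Lambda \backslash N$. We identify the tangent spaces of $N$ and $Q$ with $\n$ using left-invariant vector fields. The two components of a tangent vector are then given by the forms $dx$ and $\theta = dz - \frac12[x,dx]$. If $u : Q \to \n_1$ and $f : Q \to \n_2$ are smooth and $F(q) = q \exp(u(q)+f(q))$, then a direct calculation gives
\begin{equation}\label{eqn:pullback}
F^*dx = dx + du, \qquad F^*\theta = \theta + df - [u,dx] - \tfrac12[u,du].
\end{equation}

For the rest of this Section fix $Z = Z_j$, and let $Z^\perp$ be its orthogonal complement in $\n_2$. Choose four standard basis vectors of $\n_1$, up to sign, with $e_2 = J_Z e_1$ and $e_4 = J_Z e_3$. Let $U = \operatorname{span}(e_1,e_2)$, and let $W$ be the orthogonal complement of $U$ in $\n_1$. The coordinates $x_1$ and $x_2$ along $e_1$ and $e_2$ are defined on $Q$ modulo $2$. Call a function on $Q$ {\it admissible} if it is invariant under translation by $\exp(Z^\perp)$. When $u$ and $f$ are admissible, the map $F$ above commutes with these translations.

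\subsection{Tilting the central circles}
The flow of $Z$ is a free action of $\R/\Z$ on $Q$. We first move its orbits so that they have nonzero horizontal velocity.

\begin{lemma}\label{lem:tilt}
There is a diffeomorphism $F_0$ of $Q$, isotopic to the identity and commuting with $\exp(Z^\perp)$, such that the vector field $V = (F_0)_* Z$ satisfies $dx(V) \in U \setminus \{0\}$ and $\theta(V) \in \R Z$ at every point.
\end{lemma}

\begin{proof}
The quotient $Q/\exp(Z^\perp)$ is a principal circle bundle over a torus. Choose local trivializations with fiber coordinates $s_1, \dots, s_l$ and a subordinate partition of unity $\chi_1, \dots, \chi_l$ on the base. The admissible function $\sum_a \chi_a \cos(2\pi a s_a)$ is nonconstant on every $Z$-orbit. By compactness, some multiple $\Theta$ of it has oscillation greater than $2\pi$ on every $Z$-orbit. So $\nu = (\cos \Theta) e_1 + (\sin \Theta) e_2$ maps each orbit onto the unit circle of $U$.

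For each orbit, the function $y \mapsto \oint e^{\langle y, \nu \rangle}$ on $U$ is proper and has positive definite Hessian. Its minimum point $y$ thus depends smoothly on the orbit, and it satisfies $\oint e^{\langle y,\nu \rangle} \nu = 0$. Hence there is a smooth admissible function $u_0 : Q \to U$ with $Zu_0 = e^{\langle y,\nu \rangle}\nu \neq 0$. After multiplying $u_0$ by a small constant, the map $F_0(q) = q \exp u_0(q)$ is $C^1$-close to the identity. Since $[U,U] = \R Z$, the Lemma follows from \eqref{eqn:pullback}.
\end{proof}

\subsection{The Twisting Lemma}
We now make the tilted circles spiral in the plane of $e_3$ and $e_4$. The phase of the spiral depends only on $x_1$ and $x_2$, which the spiral does not change. This is what keeps the map a diffeomorphism.

\begin{lemma}\label{lem:twist}
There is a smooth diffeomorphism $\phi$ of $Q$, smoothly isotopic to the identity, such that at every point
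\[
\theta(D\phi\, Z) = 0 \qquad \text{and} \qquad D\phi \, Z' = Z' \quad \text{for all } Z' \in Z^\perp .
\]
\end{lemma}

\begin{proof}
Let $V$ be as in Lemma \ref{lem:tilt}. Its flow $\zeta_s$ has period $1$. Write
\[
dx(V) = v = v_1e_1+v_2e_2, \qquad \theta(V) = bZ.
\]
We will take $\phi = F_1 \circ F_0$, where $F_1(q) = q\exp(u+f)$ for admissible functions $u : Q \to W$ and $f : Q \to \n_2$. The second assertion is then automatic. By \eqref{eqn:pullback}, the first is equivalent to
\begin{equation}\label{eqn:goal}
Vf = R, \qquad \text{where} \quad R = [u,v] + \tfrac12[u,Vu] - bZ.
\end{equation}

{\it The function $u$.} Since $v \neq 0$, there are admissible functions $\eta_a$ and $\beta_a$, for $a = 1,2$, which are compactly supported in $\{v_a \neq 0\}$ and satisfy $\eta_1+\eta_2 = 1$ and $\beta_a\eta_a = \eta_a$. Choose a positive integer $m$ with $m|v_2| > |v_1|$ on the support of $\beta_2$. Put $\psi_1 = x_1$ and $\psi_2 = mx_2$, so that $V\psi_1 = v_1$ and $V\psi_2 = mv_2$.

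Let $\tau = \tau_0 Z + \tau'$, with $\tau' \in Z^\perp$ and $|\tau| \leq 1$, be a parameter, and define
\[
w = -\frac{J_{\tau'}v}{|v|^2}, \qquad c_a = \frac{2\eta_a (b+\tau_0)}{V\psi_a}.
\]
The vectors $v$ and $J_Zv$ span $U$. So \eqref{eqn:H type} shows that $w \in W$ and $[w,v] = \tau'$. For large $\lambda \in 2\pi\Z$ let
\[
u = w + \lambda^{-1/2} \sum_{a=1}^2 \bigl( \beta_a \cos(\lambda\psi_a)\, e_3 + c_a \sin(\lambda\psi_a)\, e_4 \bigr).
\]

By an {\it oscillating sum of size $\lambda^c$} we mean a function $\sum_\omega A_\omega e^{i\lambda\omega}$ with values in $\n_2$, where $\omega$ runs over $\pm\psi_a$, $\pm 2\psi_a$, and $\pm\psi_1\pm\psi_2$, subject to two conditions. Each amplitude $A_\omega(q,\tau)$ is supported over a fixed compact subset of $\{V\omega \neq 0\}$, and it is $O(\lambda^c)$ together with each of its derivatives.

Since $[e_3,e_4] = Z$, the bracket of the $a$-th summand of $u$ with its own $V$-derivative equals
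\[
\beta_a c_a (V\psi_a) Z + \lambda^{-1}(\beta_a Vc_a - c_a V\beta_a) \cos(\lambda\psi_a)\sin(\lambda\psi_a) Z.
\]
The first term here is $2\eta_a(b+\tau_0)Z$. Brackets between the two different summands have phases $\pm\psi_1\pm\psi_2$, whose $V$-derivatives do not vanish on the support of $\beta_2$. Brackets of a summand or its $V$-derivative with $v$, $w$, or $Vw$ have phases $\pm\psi_a$. Therefore
\begin{equation}\label{eqn:R}
R = \tau + \tfrac12[w,Vw] + O_\lambda,
\end{equation}
where $O_\lambda$ is an oscillating sum of size $\lambda^{1/2}$. Now apply the identity
\[
Ae^{i\lambda\omega} = V\Bigl( \frac{A}{i\lambda V\omega} e^{i\lambda\omega} \Bigr) - V\Bigl( \frac{A}{i\lambda V\omega} \Bigr) e^{i\lambda\omega}
\]
$l$ times. This gives
\begin{equation}\label{eqn:parts}
O_\lambda = Vf^{(l)} + R^{(l)},
\end{equation}
where $f^{(l)}$ and $R^{(l)}$ are admissible oscillating sums of sizes $\lambda^{-1/2}$ and $\lambda^{1/2-l}$. In particular $R^{(l)} \to 0$ in $C^{l-1}$ as $\lambda \to \infty$.

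{\it The parameter $\tau$.} To solve \eqref{eqn:goal} we need $R$ to have mean zero on every $V$-orbit. By \eqref{eqn:R} and \eqref{eqn:parts}, its mean over the orbit of $q$ converges, in the $C^\infty$ topology as a function of $(q,\tau)$, to
\[
\tau + \frac12 \int_0^1 [w,Vw](\zeta_s q)\, ds.
\]
The integral is a quadratic form in $\tau$. By the implicit function theorem and the compactness of $Q$, for large $\lambda$ the mean has a unique zero $\tau_\lambda(q)$ in a fixed small ball, and $\tau_\lambda \to 0$ in $C^\infty(Q)$. By uniqueness $\tau_\lambda$ is admissible and $V\tau_\lambda = 0$. From now on we substitute $\tau = \tau_\lambda(q)$. Only $V$-derivatives were taken above, so \eqref{eqn:R} and \eqref{eqn:parts} still hold, with the same sizes. Also $w \to 0$ in $C^\infty$.

{\it The function $f$.} The function
\[
h = R - Vf^{(2)} = \tau_\lambda + \tfrac12[w,Vw] + R^{(2)}
\]
has mean zero on each $V$-orbit and tends to $0$ in $C^1$. Put
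\[
f(q) = f^{(2)}(q) + \int_0^1 s\, h(\zeta_s q)\, ds.
\]
The $V$-derivative of the integral is $h$, and so $f$ solves \eqref{eqn:goal}.

It remains to see that $F_1$ is a diffeomorphism isotopic to the identity. The phases $\psi_a$ are constant in the directions of $W \oplus \n_2$. Hence $u$ and $f$, together with their first derivatives in these directions, tend to $0$ uniformly as $\lambda \to \infty$. Consider the maps $q \mapsto q\exp(s(u+f))$ for $0 \leq s \leq 1$. By \eqref{eqn:pullback}, their derivatives preserve $W \oplus \n_2$, are close to the identity there, and induce the identity on the quotient $U$. For large $\lambda$ they are therefore local diffeomorphisms of the closed manifold $Q$. A covering map which is homotopic to the identity is a diffeomorphism, and this completes the proof.
\end{proof}

Let $\phi_j$ be the diffeomorphism obtained from $Z = Z_j$. It is the time-one map of a smooth time-dependent vector field $E^j_t$ on $Q$, which we may take to vanish for $t$ outside a compact subset of $(0,1)$. We lift $E^j_t$ and $\phi_j$ to $N$ without changing notation. The lifted fields are bounded in $C^1$ for the left-invariant metric, and they are now fixed once and for all.

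\section{Long flow boxes and a pinched Anosov flow}\label{sec:flow}

In this Section we prove Theorem \ref{thm:flow}. Let $\Omega$ be the unit tangent bundle of $M$, let $g_t$ be the geodesic flow, and let $X$ be its generator.

\subsection{Coordinates for the geodesic flow}
We have $\Omega = \Gamma \backslash G / K_0$, where $K_0$ is the stabilizer of a unit vector. The flow is right multiplication by a one-parameter subgroup $a_t$ which commutes with $K_0$ and satisfies $a_{-t} q a_t = \delta_{e^t}(q)$ for $q \in N$. In the Anosov splitting
\[
T\Omega = \R X \oplus E^u \oplus E^s_0,
\]
the bundle $E^u$ is associated with the orthogonal action of $K_0$ on $\n = \n_1 \oplus \n_2$, and $Dg_t$ acts on it by $\delta_{e^t}$. We fix a locally homogeneous metric on $\Omega$ for which the splitting is orthogonal, the norm on $E^u$ is that of $\n$, and $\|Dg_t|E^s_0\| \leq e^{-t}$ for $t \geq 0$. We write $E^{cu} = \R X \oplus E^u$. For $r > 0$ we also use the norm $|\xi|_r = |\delta_{1/r}\xi|$ on $E^u$. Since dilations commute,
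\begin{equation}\label{eqn:free}
e^t|\xi|_r \leq |Dg_t\xi|_r \leq e^{2t}|\xi|_r \qquad (\xi \in E^u, \ t \geq 0).
\end{equation}

Let $N^-$ be the opposite nilpotent subgroup. For $g \in G$, the map
\begin{equation}\label{eqn:chart}
N^- \times N \times \R \to \Omega, \qquad (y,q,t) \mapsto \Gamma g y q a_t K_0
\end{equation}
is a local diffeomorphism. In these coordinates $X = \partial/\partial t$, and $E^u$ is tangent to the factor $N$. A vector tangent to that factor with left-invariant components $\xi \in \n$ has $|\cdot|_r$-norm equal to $|\delta_{e^t/r}\xi|$. We call an embedded image of an open subset of $N^- \times N \times \{0\}$ a {\it standard transversal}. The flow takes standard transversals to standard transversals. Their dimension is $d = \dim \Omega - 1$.

\subsection{Disjoint boxes that every orbit visits often}

\begin{lemma}\label{lem:boxes}
Let $P > 0$, let $J$ be a positive integer, and put $L = (J+2)(P+1)$. Suppose that $g_t$ has no closed orbit of length at most $L$. Then there are finitely many standard transversals $D_\nu$ and compact sets $S_\nu \subset D_\nu$ such that
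\begin{enumerate}
\item the flow embeds each $D_\nu \times [0,P]$ in $\Omega$, and the sets $g_{[0,P]}S_\nu$ are pairwise disjoint.
\item for each $x \in \Omega$ there are at least $J/2-d$ times $t \in [\frac12, L-P-\frac12]$ with $g_tx \in \bigcup_\nu S_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $P' = P+1$. By compactness there are standard transversals $D^1, \dots, D^l$, each identified with an open subset of $\R^d$, and compact sets $K^i \subset D^i$ such that $g_tD^i \cap D^i = \emptyset$ for $0 < |t| \leq L$ and the sets $g_{[-1,0]}K^i$ cover $\Omega$. The index $\nu$ will be a pair $(i,j)$ with $1 \leq j \leq J$, and $D_{ij} = g_{jP'}D^i$. By a {\it ball} in $D_{ij}$ we mean the image of a closed round ball in $D^i$. Each $S_{ij}$ will be a finite union of balls, possibly empty. Note that (1) survives if the radii of all balls are slightly increased.

Given finitely many balls, we claim that after an arbitrarily small increase of the radii no orbit segment of length $L$ has more than $d$ points on their boundary spheres. Such a segment meets each $D_{ij}$ at most once, so $d+1$ such points would lie on $d+1$ different spheres. Fix $d+1$ of the balls. The tuples of points of their transversals which lie on a common orbit are covered by countably many smooth images of open subsets of $\R^d$. The squared distances from these points to the centers therefore form a null set in $\R^{d+1}$. The claim follows by choosing the squared radii outside finitely many null sets.

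We construct the sets $S_{ij}$ by induction on $i$, preserving (1), so that the following holds.
\begin{itemize}
\item[$(*)$] For every $x \in K^i$ there are at least $J/2-d$ times $t \in (\frac12, (J+1)P'-\frac12)$ at which $g_tx$ lies in the interior of a ball.
\end{itemize}
Interiors are taken in the transversals. Property $(*)$ is not affected when balls are later enlarged or added.

Let $S$ be the union of the balls chosen before step $i$, enlarged as in the claim. For $x \in K^i$, call $j \in \{1, \dots, J\}$ {\it free} if $g_tx \notin S$ whenever $|t-jP'| \leq P$. Suppose that $j_0$ indices are free. One visit to $S$ prevents at most two indices from being free. So $x$ visits $S$ at least $(J-j_0)/2$ times during $[1,(J+1)P'-1]$, and all but at most $d$ of these visits are to the interior of a ball. Choose a round ball $B_x \subset D^i$ about $x$ so small that, for all of its points, the free indices of $x$ are still free and these interior visits still occur, at times changed by less than $\frac12$.

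Cover $K^i$ by the interiors of finitely many $B_x$. For each of them, and each index $j$ which is free for $x$, put $g_{jP'}B_x$ into $S_{ij}$. The new boxes are disjoint from the old ones by freeness. The boxes over $S_{ij}$ and $S_{ij'}$ are disjoint for $j \neq j'$ because $P' > P$ and $D^i$ does not return to itself. Every point of $K^i$ now has at least $j_0 + (J-j_0)/2 - d \geq J/2-d$ interior visits, which is $(*)$.

Finally, every orbit reaches some $K^i$ within time $1$, and so $(*)$ implies (2).
\end{proof}

\subsection{The perturbed flow}
Let $T$ and $J$ be large, to be specified below, and put
\[
P = (k+1)T+k, \qquad L = (J+2)(P+1) = (J+2)(k+1)(T+1).
\]
Assume that $M$ has no closed geodesic of length at most $L$, and apply Lemma \ref{lem:boxes}. Choose open sets $U_\nu$ with $S_\nu \subset U_\nu \subset D_\nu$ such that the {\it boxes} $g_{[0,P]}U_\nu$ are still pairwise disjoint. Choose smooth functions $\chi_\nu : U_\nu \to [0,1]$ with compact support which equal $1$ near $S_\nu$.

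For $1 \leq j \leq k$ let $t_j = jT+j-1$. The intervals $I_j = [t_j,t_j+1]$ divide the rest of $[0,P]$ into $k+1$ intervals of length $T$. For small $r > 0$ put $r_j = re^{-t_j}$. In the coordinates \eqref{eqn:chart} on the $\nu$-th box define
\[
Y(y,q,t) = \chi_\nu(y,q) \sum_{j=1}^k \bigl( (\delta_{r_j})_* E^j_{t-t_j} \bigr)(q),
\]
and set $Y = 0$ outside the boxes. Then $Y$ is a smooth section of $E^u$, and $|Y| = O(r)$ in the fixed metric. For $0 \leq s \leq 1$ let $f^s_t$ be the flow of $X+sY$. Since $E^u$ is integrable and invariant under $g_t$, this flow preserves both $E^u$ and $E^{cu}$. An orbit which enters a box does so at $t = 0$ and leaves it exactly $P$ units of time later. We call a complete passage through a box {\it good} if $s = 1$ and $\chi_\nu = 1$ in a neighborhood of the passage.

\begin{lemma}\label{lem:passage}
There is a constant $C_1 \geq 1$, depending only on the fields $E^j_t$, such that the following holds for all sufficiently small $r$. Along an orbit segment of $f^s$ of duration $t$ inside one box,
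\[
C_1^{-1}e^t|\xi|_r \leq |Df^s_t\xi|_r \leq C_1e^{2t}|\xi|_r \qquad (\xi \in E^u).
\]
Along a good passage, $|Df^1_P\xi|_r \leq C_1e^{2P-T}|\xi|_r$.
\end{lemma}

\begin{proof}
The coordinate $y$ is constant along the orbit and along $E^u$. During $I_j$ we use the coordinate $q' = \delta_{1/r_j}q$. In this coordinate the motion is the flow of
\[
s\,\chi_\nu(y,\delta_{r_j}q')\,E^j_{t-t_j}(q'),
\]
and a vector with left-invariant components $\xi'$ has $|\cdot|_r$-norm $|\delta_{e^{t-t_j}}\xi'|$. For small $r$, the gradient of $q' \mapsto \chi_\nu(y,\delta_{r_j}q')$ in the left-invariant metric has norm at most $1$. So the $C^1$ norm of the displayed field is bounded in terms of $E^j_t$ alone. By Gronwall's inequality, $|\cdot|_r$-norms change by a bounded factor during $I_j$. Outside these $k$ intervals \eqref{eqn:free} applies, and the first assertion follows.

Along a good passage, describe vectors by their normalized components $\delta_{e^t/r}\xi$. The derivative of the passage on $E^u$ is then
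\[
\delta_{e^T} B_k \, \delta_{e^T} \cdots \delta_{e^T} B_1 \, \delta_{e^T}, \qquad B_j = \delta_e \circ D\phi_j,
\]
where each $D\phi_j$ is evaluated at some point of $N$. Let $\Pi$ be the orthogonal projection of $\n$ onto $\n_2$. Substitute $\delta_{e^T} = e^{2T}\Pi + e^T(1-\Pi)$ and expand the product. By Lemma \ref{lem:twist}, $\Pi B_j\Pi$ is $e^2$ times the orthogonal projection onto $Z_j^\perp$, no matter at which point it is evaluated. Hence
\[
\Pi B_k \Pi \cdots \Pi B_1 \Pi = 0.
\]
Each of the remaining $2^{k+1}-1$ terms has norm at most $e^{2(k+1)T-T}\prod_j\|B_j\|$. This proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
Since $C_1$ does not depend on $T$ or $J$, we can choose these so that
\begin{equation}\label{eqn:choice}
\Bigl(\frac{L}{P}+2\Bigr)\log C_1 < \frac{\e L}{2}, \qquad \Bigl(\frac{J}{2}-d\Bigr)T > \Bigl(\frac{1}{2k+2}-\frac{\e}{2}\Bigr)L.
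\end{equation}
This fixes $L$ in terms of $\H$ and $\e$. Given $M$, we next fix the boxes and the functions $\chi_\nu$, and we choose $r$ last.

As $r \to 0$ we have $Y \to 0$ uniformly. So the orbit segments of $f^s$ of duration $L$, and their velocities, converge uniformly to those of $g_t$. This has two consequences for small $r$. First, by Lemma \ref{lem:boxes}(2), every such segment of $f^1$ contains at least $J/2-d$ good passages. Second, the map induced by $Df^s_L$ on $T\Omega/E^{cu}$ is close to that induced by $Dg_L$. Indeed, $X+sY$ is tangent to the smooth foliation integrating $E^{cu}$, so the induced map is the linear holonomy of this fixed foliation along the segment. Thus
\begin{equation}\label{eqn:quotient}
\|Df^s_L \text{ on } T\Omega/E^{cu}\| < e^{-(1-\e)L}.
\end{equation}
A segment of duration $L$ makes at most $L/P+2$ passages through boxes, complete or not. Combining \eqref{eqn:free}, Lemma \ref{lem:passage}, and \eqref{eqn:choice} gives, for nonzero $\xi \in E^u$,
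\begin{equation}\label{eqn:unstable}
|Df^s_L\xi|_r > e^{(1-\e)L}|\xi|_r \quad (0 \leq s \leq 1), \qquad |Df^1_L\xi|_r < e^{(\kappa+\e)L}|\xi|_r.
\end{equation}
Fix such an $r$. The norm $|\cdot|_r$ is now equivalent to the fixed norm.

It remains to find the stable bundle of $f^s$. With respect to $E^{cu} \oplus E^s_0$ write
\[
Df^s_{jL} = \begin{pmatrix} A_j & B_j \\ 0 & D_j \end{pmatrix}.
\]
We have $E^{cu} = \R(X+sY) \oplus E^u$, so the maps $A_j^{-1}$, $j \geq 0$, are uniformly bounded by \eqref{eqn:unstable}. By \eqref{eqn:quotient}, $\|D_j\| \leq e^{-(1-\e)jL}$. Hence the series
\[
-\sum_{j \geq 0} A_{j+1}(x)^{-1} B_1(f^s_{jL}x) D_j(x)
\]
converges uniformly to a continuous bundle map $E^s_0 \to E^{cu}$. Its graph is invariant under $Df^s_L$ and is contracted at the same rate as the maps $D_j$. The graph consists exactly of the vectors whose forward images tend to $0$, and so it is invariant under the whole flow. Therefore each $f^s$ is an Anosov flow with unstable bundle $E^u$, and $f_t = f^1_t$ satisfies the stated estimates.
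\end{proof}

\section{The action on the space of weak stable leaves}\label{sec:action}

We will use two standard facts. The first is structural stability: an Anosov flow is orbit equivalent to every $C^1$-close flow, by a homeomorphism close to the identity which preserves the direction of orbits and matches the weak stable foliations (see \cite{KH}). The second is the section theorem (\cite[Section 3]{HPS}, \cite[Theorem 5.18]{Shub}). Suppose that a smooth, fiberwise affine map of a vector bundle over a closed manifold covers a diffeomorphism $h$ and contracts fibers by a factor $c<1$. If $c\,\|Dh^{-1}\|^{1+\alpha} < 1$, then its unique continuous invariant section is $C^{1+\alpha}$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $2/\kappa = 1+1/(4k+3)$, we can choose $\e > 0$ with
\begin{equation}\label{eqn:bunching}
(1+\alpha)(\kappa+\e) < 2(1-\e).
\end{equation}
Let $L$ be given by Theorem \ref{thm:flow}. A cocompact lattice is virtually torsion-free and residually finite, and it has finitely many conjugacy classes of translation length at most $L$. So it has a subgroup $\Gamma$ of finite index to which Theorem \ref{thm:flow} applies. Let $f_t$ be the resulting flow, generated by $X+Y$.

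{\it A family of flows.} Fix a closed orbit $\mathcal{O}$ of $f_t$. Near one of its points choose a foliation chart for $E^u$, with leaf coordinate $w$, in which $\mathcal{O}$ is a single arc contained in $\{w = 0\}$. Let $Y' = \beta \sum_i w_i\,\partial/\partial w_i$, where $\beta \geq 0$ is a bump function which is positive at the chosen point. Let $f_{\sigma,t}$ be the flow of $X+Y+\sigma Y'$. It preserves $E^u$ and $E^{cu}$, and the strict inequalities \eqref{eqn:quotient} and \eqref{eqn:unstable} persist for small $|\sigma|$. So these flows are Anosov and satisfy the estimates of Theorem \ref{thm:flow} uniformly. Along $\mathcal{O}$ the field $Y'$ vanishes, and its derivative along $E^u$ is $\beta$ times the identity. Thus $\mathcal{O}$ is a closed orbit of each $f_\sigma$, and its unstable multipliers are those of $f$ multiplied by $e^{c_0\sigma}$, for a constant $c_0 > 0$.

{\it The weak stable foliation.} Modulo the direction of the flow, $Df_{\sigma,t}$ has the form $\left(\begin{smallmatrix} A & B \\ 0 & D \end{smallmatrix}\right)$ with respect to the smooth splitting $E^u \oplus E^s_0$. The weak stable bundle corresponds to the graph of a continuous bundle map $S : E^s_0 \to E^u$ satisfying
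\[
S(x) = A^{-1}\bigl(S(f_{\sigma,t}x)D - B\bigr).
\]
So $S$ is the invariant section of an affine bundle map which covers $f_{\sigma,-t}$ and contracts fibers by $Ce^{-2(1-\e)t}$. Also $\|Df_{\sigma,t}\| \leq Ce^{(\kappa+\e)t}$. By \eqref{eqn:bunching} the section theorem applies for large $t$. Hence the weak stable foliation $\mathcal{F}_\sigma$ has a $C^{1+\alpha}$ tangent bundle, and so its holonomy maps between smooth transversals are $C^{1+\alpha}$.

The same argument applies to the flow on $\Omega \times (\R/2\pi\Z)$ which fixes the second coordinate $\vartheta$ and uses the parameter $\sigma = \sigma_0\sin\vartheta$, for small $\sigma_0$. By variation of constants its derivative has the same growth bound. So the holonomy maps are $C^1$ jointly in the point and in $\sigma$.

{\it The actions.} Lift everything to the unit tangent bundle $\widetilde\Omega$ of $\H$. Structural stability along our path of Anosov flows gives an orbit equivalence from $f_\sigma$ to $g$ which is homotopic to the identity. It lifts to a $\Gamma$-equivariant homeomorphism of $\widetilde\Omega$. Composing this with the forward endpoint map gives a $\Gamma$-equivariant topological fiber bundle
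\[
\pi_\sigma : \widetilde\Omega \to \partial\H
\]
whose fibers are the leaves of $\mathcal{F}_\sigma$. Every point has arbitrarily small neighborhoods in which the fibers are path connected, and so lie in single plaques. Hence $\pi_\sigma$ is locally injective on transversals.

Let $\Sigma \subset \widetilde\Omega$ be the set of outward unit normals to a round sphere in $\H$. As the radius tends to infinity, the tangent spaces of $\Sigma$ approach $E^u$ uniformly. So we can fix the radius so that $\Sigma$ is transverse to all of the foliations $\mathcal{F}_\sigma$. By invariance of domain $H_\sigma = \pi_\sigma|_\Sigma$ is a local homeomorphism. Since $\Sigma$ is compact and connected and $\partial\H$ is simply connected, $H_\sigma$ is a homeomorphism. We define an action on the standard sphere $\Sigma$ by
\[
\rho_\sigma(\gamma) = H_\sigma^{-1} \circ \gamma \circ H_\sigma.
\]
Then (1) holds by construction. The map $\rho_\sigma(\gamma)$ is the smooth map $\gamma : \Sigma \to \gamma\Sigma$ followed by the map which sends a point of $\gamma\Sigma$ to the unique point of $\Sigma$ on the same leaf. The latter is locally a holonomy map of $\mathcal{F}_\sigma$. So $\rho_\sigma$ is an action by $C^{1+\alpha}$ diffeomorphisms, and it depends continuously on $\sigma$ in the $C^1$ topology.

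{\it The multipliers.} Let $\gamma \neq 1$. By the orbit equivalence there are $x \in \widetilde\Omega$ and $t > 0$ with $\gamma f_{\sigma,t}(x) = x$, and $\pi_\sigma(x)$ is the repelling fixed point of $\gamma$. The map $\gamma f_{\sigma,t}$ preserves the strong unstable leaf of $x$, which is a smooth transversal, and $\pi_\sigma \circ \gamma f_{\sigma,t} = \gamma \circ \pi_\sigma$. So holonomy gives a $C^1$ conjugacy between the germ of this map at $x$ and the germ of $\rho_\sigma(\gamma)$ at its repelling fixed point. The eigenvalues of the latter are therefore the unstable multipliers of a closed orbit of period $t$. By Theorem \ref{thm:flow},
\[
e^{(1-\e)t} \leq \mu_- \leq \mu_+ \leq e^{(\kappa+\e)t},
\]
and (2) follows from \eqref{eqn:bunching}.

Finally, a conjugacy matches the repelling fixed points of each $\gamma$. If it is bi-Lipschitz, then it changes the norm of the derivative of $\gamma^j$ at this point by a factor which is bounded independently of $j \in \Z$. By the spectral radius formula it preserves $\mu_-$ and $\mu_+$. The standard action has $\mu_+ = \mu_-^2$, which is excluded for $\rho_\sigma$ by (2). For the element $\gamma$ corresponding to $\mathcal{O}$, the number $\mu_+$ is a strictly increasing function of $\sigma$. This proves (3).
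\end{proof}

\end{document}
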